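\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title[Maximal entropy for dilute Lorentz gases]{Measure of maximal entropy and closed orbits for dilute Lorentz gases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the billiard flow outside balls of radius $r$ centred at the points of a lattice in $\mathbb R^d$, $d\ge2$. For every sufficiently small $r$, we show that there is a unique measure of maximal entropy, that it is Bernoulli, that closed orbits equidistribute towards it, and that the number of closed orbits of length at most $T$ is asymptotic to $e^{hT}/hT$. The horizon is infinite, and nothing is assumed about the complexity of the singularities or the recurrence to them.
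\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
A measure of maximal entropy (MME) for a continuous flow $\Phi^t$ on a compact space is an invariant probability measure whose entropy under $\Phi^1$ equals $\htop(\Phi^1)$. By the work of Bowen \cite{Bo1} and Margulis \cite{Ma}, a mixing Anosov flow has exactly one MME, and this measure governs the counting and the distribution of closed orbits.

Sinai billiards are hyperbolic, but their derivative blows up at grazing collisions. For \emph{planar} tables with \emph{finite horizon}, Baladi and Demers \cite{BD} constructed the unique MME of the collision map under a condition of sparse recurrence to singularities. Baladi, Carrand and Demers \cite{BCD}, building on \cite{Ca1}, treated the flow under a similar condition, and pointed to equidistribution as the harder problem lying beyond. Since then, Carrand \cite{Ca2} has proved existence without sparse recurrence, as well as equidistribution for the map when the singularities are negligible. Climenhaga and Day \cite{CD} have removed the condition for the map. Uniqueness for flows with infinite horizon is listed as open in \cite[Problem 8.5]{DL}.

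These works use the fact that a singularity cuts an unstable curve at a point. In dimension $d\ge3$ it cuts an unstable manifold along a hypersurface, which may itself carry entropy, and whose curvature is unbounded under iteration. The complexity of the singularities can also grow exponentially \cite{BT2}. For the Liouville measure, ergodicity holds when the scatterers are balls \cite{SC,BCST}, while the exponential mixing theorem of \cite{BT1} assumes a complexity bound for which no example is known (see \cite[\S1.2]{Ex}). Burago, Ferleger and Kononenko \cite{BFK} proved that the topological entropy is finite, and estimated it for small scatterers; see also \cite{Ch,Che}. We know of no earlier theorem on uniqueness of the MME, or on the asymptotic number of closed orbits, for a Sinai billiard with $d\ge3$.

We prove both for the classical model, the periodic Lorentz gas with spherical scatterers, as soon as it is dilute. This model also describes the relative motion of two small hard balls on a flat torus.

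\subsection{Results}
Let $d\ge2$, and let $\Gamma\subset\mathbb R^d$ be a lattice, scaled so that its shortest nonzero vectors have length one. Remove from $\mathbb R^d/\Gamma$ the open ball of radius $r$ centred at $0$. Let $\Phi^t$ be the unit speed billiard flow on this table. It is continuous once incoming and outgoing vectors are identified. Let $\cP$ be the set of primitive vectors of $\Gamma$, and define $h_0>0$ by
\begin{equation}\label{h0}
\sum_{w\in\cP}\frac1{1+e^{h_0|w|}}=1\, .
\end{equation}

\begin{theorem}\label{main}
There is $r_0=r_0(\Gamma)>0$ such that, for every $r\in(0,r_0)$, the flow $\Phi^t$ has a unique MME $\nu_*$. This measure is Bernoulli. It is adapted: almost no trajectory has a tangency, and the logarithm of the cosine of the collision angle is integrable for the induced measure on collisions. Moreover, $\htop(\Phi^1)\to h_0$ as $r\to0$.
\end{theorem}

By a closed orbit we mean a primitive periodic orbit $\gamma$ with at least one transversal collision. (This discards the continuous families of straight lines.) Let $\ell(\gamma)$ be its length and $\nu_\gamma$ its invariant probability measure.

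\begin{theorem}\label{count}
Let $r\in(0,r_0)$ and $h=\htop(\Phi^1)$. As $T\to\infty$,
\[
\pi(T):=\#\{\gamma:\ell(\gamma)\le T\}\sim\frac{e^{hT}}{hT}\, ,\qquad
\frac1{\pi(T)}\sum_{\ell(\gamma)\le T}\nu_\gamma\longrightarrow\nu_*\ \text{ weakly.}
\]
\end{theorem}

No radius below $r_0$ is excluded. We do not treat larger radii, and we prove neither full support of $\nu_*$ nor a rate of mixing.

For small $r$, trajectories with short flights form a horseshoe. This alone does not give uniqueness. Long flights graze other balls, whether a nearly grazing itinerary can be realised depends on its remote past and future, and rare constraints of infinite range could produce several MMEs. The work is to show that this dependence is summable.

Apart from classical ergodic theory, we use one external result, due to Ledrappier, Lima and Sarig.

\begin{theorem}[{\cite[\S\S3--5]{LLS}}]\label{LLS}
Consider the suspension of a topologically transitive countable Markov shift, not reduced to a cycle, under a H\"older roof $\tilde\tau$ bounded away from $0$ and $\infty$. Assume that it has an MME, with finite entropy $h$ and base measure $\mu$.

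\noindent(a) The MME is unique, and $\mu$ charges all cylinders. The one-sided version of $\mu$ is $\rho\, m$, where $m$ is fixed by the dual Ruelle operator of a one-sided H\"older function cohomologous to $-h\tilde\tau$, and $\log\rho$ is uniformly H\"older on one-cylinders.

\noindent(b) If the periods of the flow lie in no discrete subgroup of $\mathbb R$, the MME is Bernoulli.
\end{theorem}

The plan is as follows. Section~\ref{sec2} codes trajectories by blocks of flights, using convexity of length as in \cite{BFK}, and gives a criterion for gluing itineraries.

Section~\ref{sec3} contains the first key lemma. It says that an almost exact tangency confines the future to a set of itineraries of exponentially small weight, unless further near tangencies destroy the regularity of the singular hypersurface. The idea of a gap between the entropy of a boundary and the full entropy goes back to Buzzi \cite{Bu}, and the way we avoid hyperplanes recalls \cite{KLW}.

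The second key lemma, in Section~\ref{sec4}, handles these further near tangencies by induction on the scale. It gives a polynomial bound, as in the planar estimates of \cite{DK}. That lemma needs a uniform counting bound and in turn implies it, so the two are proved together. The counting bound uses Bowen's gluing argument \cite{Bo2} and the prefix--suffix decomposition of Climenhaga and Thompson \cite{CT}. We then build a Markov shift, in the spirit of \cite{Cl}, and count closed orbits by Margulis' method \cite{Ma}.

\section{Notations. Contraction. Gluing Lemma}\label{sec2}

We first choose a large parameter $R$, and then $r$ small. Each statement below holds for all large $R$ and all $r\le r(R)$. Constants $C,c>0$ depend only on $\Gamma$. Constants $C_R$ may also depend on $R$, and we assume $C_R\le r^{-1/200}$. Put $\theta=r^{0.99}$.

Lift trajectories to $\mathbb R^d$. The \emph{itinerary} of a trajectory is the sequence of \emph{steps} $w_k=z_{k+1}-z_k$, where $z_k+r\bn_k$ ($z_k\in\Gamma$, $|\bn_k|=1$) are its transversal collision points. It satisfies
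\begin{equation}\label{steps}
w_k\in\cP\, ,\qquad w_k\ne w_{k-1}\, .
\end{equation}
Indeed, if $w_k=jw$ with $w\in\Gamma$ and $j\ge2$, the flight contains the point $z_k+w+r((1-\frac1j)\bn_k+\frac1j\bn_{k+1})$. This point is inside a ball, as $\bn_k\ne\bn_{k+1}$. If $w_k=w_{k-1}=w$, both neighbouring collisions lie strictly above the tangent plane at the $k$th one. Thus $\bn_k\cdot(\pm w+r\bn_{k\pm1})>r$, and adding these inequalities gives a contradiction. All sequences of steps below satisfy \eqref{steps}.

A step is \emph{short} if $|w|\le R$, and \emph{long} otherwise. A vertex between two short steps is a \emph{cut}. A \emph{block} is a finite sequence of steps which begins and ends with a short step and contains no cut. It is \emph{simple} if it is a single step, and \emph{complex} otherwise. A \emph{word} is a finite sequence of blocks, and $|u|$ denotes the sum of the lengths of the steps of the word $u$. In a sequence of blocks, cut $i$ is the left end of block $i$.

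A \emph{string} with given steps is a polygon with vertices $p_k=z_k+r\bn_k$, $|\bn_k|\le1$, whose edges $p_{k+1}-p_k=\tau_k\bv_k$, $|\bv_k|=1$, satisfy at interior vertices
\begin{equation}\label{string}
\bv_k-\bv_{k-1}=f_k\bn_k\, ,\qquad f_k\ge0\, ,\qquad |\bn_k|=1\ \text{ if } f_k>0\, .
\end{equation}
By convexity of length, finite strings are exactly the shortest polygons with given ends and with vertices in the given closed balls. By compactness, infinite sequences of steps carry strings too. A string which avoids all open balls is a billiard trajectory, and then $f_k$ is twice the cosine of the collision angle.

For two strings with the same steps, we write $\delta$ for the difference of their data (primed minus unprimed), and a bar for the average. We have
\begin{gather*}
(\delta p_{k+1}-\delta p_k)\cdot\delta\bv_k=\bar\tau_k|\delta\bv_k|^2\, ,\\
\delta p_k\cdot(\delta\bv_k-\delta\bv_{k-1})=r(f_k+f_k')(1-\bn_k\cdot\bn_k')\ge0\, .
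\end{gather*}
Summing,
\begin{equation}\label{energy}
\sum_{a\le k<b}\bar\tau_k|\delta\bv_k|^2\le\delta p_b\cdot\delta\bv_{b-1}-\delta p_a\cdot\delta\bv_a\, .
\end{equation}
For bi-infinite strings the right side is bounded. So $\delta\bv_k\to0$ at both ends, and then $\delta\bv_k\equiv0$. The vertices with $f_k>0$ therefore coincide. In particular, a bi-infinite itinerary determines its trajectory.

\begin{lemma}[Contraction]\label{contr}
Consider two strings with the same word.

\noindent(a) On a block with end vertices $a<b$, put $D=|\delta\bn_a|+|\delta\bn_b|$. Then
\[
\sum_{a\le k<b}\tau_k|\delta\bv_k|^2\le Cr^2D^2\, .
\]
If both strings avoid the open balls, then $|\delta\bn_k|\le C(1+\sqrt s)D$, where $s$ is the length of the string from $p_k$ to $p_b$.

\noindent(b) At a cut which is $j$ blocks away from the nearer end, $|\delta\bn|\le2\theta^j$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{energy}, since $\tau_k\ge1/2$. For the second, the relations $|\bn_k|=1$, $\bn_k\cdot(\bv_k+\bv_{k-1})=0$ and \eqref{string} give
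\begin{gather*}
\delta\bn_k\cdot(\bar\bv_k+\bar\bv_{k-1})=-\bar\bn_k\cdot(\delta\bv_k+\delta\bv_{k-1})\, ,\\
\delta\bn_k\cdot(\bar\bv_k-\bar\bv_{k-1})=\tfrac14\delta f_k|\delta\bn_k|^2\, .
\end{gather*}
Here $|\delta f_k|\le|\delta\bv_k|+|\delta\bv_{k-1}|$. Now $r(\delta\bn_{k+1}-\delta\bn_k)=\bar\tau_k\delta\bv_k+\delta\tau_k\bar\bv_k$, with $\delta\bv_k\perp\bar\bv_k$. Hence $|\delta\tau_k|\le Cr(|\delta\bv_{k-1}|+|\delta\bv_k|+|\delta\bv_{k+1}|)$, where terms outside the block are replaced by $D$. Sum from $k$ to $b$ and apply the Cauchy--Schwarz inequality.

For (b), note that $\bv_k=w_k/|w_k|+O(r)$, so $f_k\ge1/C_R$ at a cut. There, $|\delta\bn_k|\le C_R(|\delta\bv_k|+|\delta\bv_{k-1}|)$. By (a), this is at most $\theta$ times the larger of the values of $|\delta\bn|$ at the two neighbouring cuts. Iterate.
\end{proof}

Let $\Sigma$ be the set of bi-infinite sequences of blocks whose string avoids the open balls. It is closed in the product topology and invariant under the shift $\sigma$. Let $\cL_n$ be its set of words with $n$ blocks, and $\cL=\bigcup_n\cL_n$. Let $\tau(x)$ be the length of the string of $x$ over block $0$, and $\tau_n=\sum_{0\le i<n}\tau\circ\sigma^i$. A flight with a short step stays at distance at least $1/C_R$ from all balls but those at its ends. So simple blocks never obstruct membership in $\Sigma$.

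Let $x\in\Sigma$, and let $x_i=B$ be complex. The \emph{events} of this block are:
\begin{itemize}
\item its interior vertices (\emph{hits}), with margin $\min(f_k,1)$;
\item the pairs formed by a flight and a ball, not at its ends, at distance less than $r$ from it (\emph{misses}), with this distance as margin.
\end{itemize}
Given $B$, there are at most $C|B|$ possible events. An event $E$ with margin $r^{\lambda_E}$ has \emph{depth} $\lambda_E\in[0,\infty]$. The \emph{size} of the block is
\[
\chi_i(x)=|B|+\sum_E\lambda_E(x)\ \ge R\, .
\]
Simple blocks have size $0$. For $n\ge0$, the \emph{bad words of radius $n$} are the elements of
\[
\cB_n=\{x_{[-n,n]}:x\in\Sigma,\ x_0\text{ complex},\ \chi_0(x)\ge n/10\}\, .
\]
Every concentric subword of a bad word is bad.

\begin{lemma}[Gluing Lemma]\label{glue}
Let $y$ be a bi-infinite sequence of blocks. Suppose that each complex block of $y$ is the centre of a subword of $y$ which lies in $\cL$ and is not bad. Then $y\in\Sigma$.
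\end{lemma}

\begin{proof}
Take such a subword, of radius $n$, and $x\in\Sigma$ containing it. The central block has size $\chi<n/10$ in $x$. We compare the strings of $x$ and $y$ on this block. Lemma~\ref{contr} gives $D\le4\theta^n\le r^{2\chi}$ and $|\delta\bv_k|\le Cr^{2\chi+1}$. All margins of $x$ there are at least $r^\chi$. So all $f_k'$ are positive, and $|\delta p_k|\le Cr^{\chi+2}$ by \eqref{string}. The flights of $y$ in this block therefore enter no open ball.
\end{proof}

\section{Preparations}\label{sec3}

\subsection{Weights}
By \eqref{h0}, the transition probabilities
\[
\mathbb P(w\to w')=\frac{1+e^{-h_0|w|}}{1+e^{h_0|w'|}}\, ,\qquad w'\ne w\, ,
\]
define a Markov chain on $\cP$. A path $w_1,\dots,w_n$ has probability within a factor $2$ of $e^{-h_0\sum|w_k|}$. Fix a finite set $\mathcal E\subset\cP$ whose directions are $\frac1{10}$-dense in the unit sphere. Its elements are short. Every allowed transition to an element of $\mathcal E$ has probability at least some $p_0=p_0(\Gamma)>0$.

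Let $L(u)$ be the least length of a polygon with word $u$, with vertices in the closed balls and free ends. Then $(1-2r)|u|\le L(u)\le|u|$, and
\begin{equation}\label{almost}
0\le L(uu')-L(u)-L(u')\le2r\, ,\qquad 0\le\tau_n(x)-L(x_{[0,n)})\le4r\, .
\end{equation}

Put $\kappa=10^{-4}$ and $K=1+24/\kappa$. For a complex block $B$ with $m$ steps, put $M(B)=|B|^3K^m$. Then
\begin{equation}\label{eps}
\ve:=\sum_{B\text{ complex}}M(B)^8e^{-h_0|B|/4}\longrightarrow0\qquad\text{as }R\to\infty\, .
\end{equation}
Indeed, up to its last step, $B$ is a nonempty concatenation of \emph{units}. A unit is a long step, or a short step followed by a long one. For each $a>0$, the sum of $e^{-a|\cdot|}$ over all units tends to $0$.

The function $s\mapsto\lim\frac1n\log\sum_{u\in\cL_n}e^{-sL(u)}$ is thus finite, continuous and strictly decreasing for $s>h_0/2$. Let $h$ be its zero. All words made of simple blocks belong to $\cL$. Comparing with the chain $\mathbb P$, and with the analogous chain on short steps, we get
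\begin{equation}\label{hbounds}
h_0-Ce^{-h_0R/2}\le h\le h_0/(1-2r)\, .
\end{equation}
We shall see that $h=\htop(\Phi^1)$. Define the \emph{weight} $W(u)=e^{-hL(u)}$. The weight of a set of words is the sum of their weights, and $Z_n=W(\cL_n)$. Then
\[
W(uu')\le W(u)W(u')\, ,\qquad Z_n\ge1\, ,\qquad W(u)\le e^{-3h_0|u|/4}\, .
\]

\subsection{First Key Lemma}
If $E$ is an event of the block $x_0=B$, let $\chi^E_0(x)$ be $|B|$ plus the sum of the depths of the hits of this block which come after $E$.

\begin{lemma}[A Tangency Constrains the Future]\label{key1}
There is $\eta=\eta(\Gamma)>0$ with the following property. Fix integers $n\ge3T\ge3$, a word $u^-\in\cL_n$, a complex block $B$ and an event $E$ of $B$. Let $Y$ be the set of $x\in\Sigma$ such that
\[
x_{[-n,0]}=u^-B\, ,\qquad\lambda_E(x)\ge3T\, ,\qquad\chi_0^E(x)+\sum_{i=1}^T\chi_i(x)\le\kappa T\, .
\]
Then $W\{x_{[1,T]}:x\in Y\}\le Ce^{-\eta T}$.
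\end{lemma}

\begin{proof}
We may assume $Y\neq\emptyset$, so that $T\ge R/\kappa$. In this proof we write $\chi_0$ for $\chi^E_0$. Call an integer $t\in[T/2,T]$ \emph{tame} for $x\in Y$ if
\begin{equation}\label{tame}
\chi_{t-j}(x)+\dots+\chi_{t-1}(x)\le8\kappa j\qquad\text{for }1\le j\le t\, .
\end{equation}
By the maximal inequality (Pliss' lemma), at most $T/8$ values of $t$ violate \eqref{tame}. So at least $T/4$ are tame.

\smallskip\noindent\emph{Claim.} If $t$ is tame for $x$, there is a unit vector $e$, orthogonal to the flight of $x$ arriving at cut $t$, with the following property. For every $x'\in Y$ with $x'_{[1,t)}=x_{[1,t)}$, we have $|e\cdot\delta\bn|\le1/10$ at cut $t$.

\smallskip\noindent\emph{Step 1: The claim implies the lemma.}
Choose $w^\pm\in\mathcal E$ with directions within $1/10$ of $\pm e$. Both differ from the step arriving at cut $t$. If the next step of $x'$ is $w^\pm$, then $\pm e\cdot\bn'\ge1/3$ by \eqref{string}. So at least one of $w^\pm$ is never the next step in $Y$.

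Call a finite sequence of steps \emph{critical} if it leads from cut $1$ to a tame cut of some $x\in Y$. We have attached an excluded next step in $\mathcal E$ to each critical sequence. Every word $u=x_{[1,T]}$ with $x\in Y$ has at least $T/4$ critical proper prefixes, and never takes the excluded step. For the chain $\mathbb P$ started from the last step of $B$, this behaviour has probability at most $(1-p_0)^{T/4}$. The events ``the first $T$ blocks form $u$'' are disjoint and have probability at least $ce^{-h_0|u|}$. Finally $|u|\le(R+1)T$, so \eqref{hbounds} gives $W(u)\le e^{-h_0|u|}(1-p_0)^{-T/8}$. The lemma follows.

\smallskip\noindent\emph{Step 2: A Jacobi field.}
If $E$ is a miss, add to each of the two strings the point of that flight closest to the ball. This new vertex has $f=0$, and we let $\bn$ be the unit vector pointing to it from the centre of the ball. In all cases $E$ is now a vertex, and $f_E,f'_E\le r^{3T}$.

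Put $\Theta=r^{-2t/5}$. We work on the part of the string of $x$ which ends at cut $t$, and which starts a time $\Theta$ before $E$, or at cut $-t$ if this comes later. This part contains block $0$. We regard its starting point as a vertex. On $x'$, we take the starting point on the line of the same flight, at the same distance from the next vertex.

Consider vectors $\xi_k\in\mathbb R^d$ at the vertices, with $\xi=0$ at both ends, $\xi_E\cdot\bn_E=1$, and $\xi_k\cdot\bn_k=0$ for $k\ne E$. Write
\[
\xi_{k+1}-\xi_k=\tau_k\zeta_k+\beta_k\bv_k\, ,\qquad\zeta_k\perp\bv_k\, .
\]
Choose $\xi$ minimising $\sum\tau_k|\zeta_k|^2+\sum(f_k/r)|\xi_k|^2$. Where $f_k=0$, we may and do take $\xi_k\perp\bv_k$. At interior vertices,
\begin{equation}\label{jac}
\zeta_k-\zeta_{k-1}=(f_k/r)\xi_k+\phi_k\bn_k\qquad\text{for some }\phi_k\in\mathbb R\, .
\end{equation}
Taking the scalar product with $\bv_k+\bv_{k-1}$ gives
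\begin{equation}\label{slide}
|\xi_k\cdot(\bv_k+\bv_{k-1})|\le r(|\zeta_k|+|\zeta_{k-1}|)\, .
\end{equation}
Let $J$ be the component of $\xi$ orthogonal to the flight, interpolated linearly along flights, so that $J'=\zeta$. At a vertex other than $E$, the norm $|J|$ is continuous, and $J\cdot J'$ jumps by $(f_k/r)|\xi_k|^2\ge0$. Hence $|J|$ is convex on each side of $E$.

Before $E$, convexity gives $|J|\le|\xi_E|$. If the starting point is a time $\Theta$ before $E$, it also gives $|\zeta|\le|\xi_E|/\Theta$ on the first flight. Summation by parts gives $\sum_{k<E}\tau_k|\zeta_k|^2\le|\xi_E||\zeta_{E-1}|$. With \eqref{slide}, we conclude that
\begin{equation}\label{before}
|\xi_k|,\ |\zeta_k|,\ |\phi_k|\le CG\quad\text{for }k\le E\, ,\qquad G:=|J(E^+)|+|\zeta_E|\, .
\end{equation}
In particular $G\ge c$.

After $E$, all $f_k$ are positive. There $|\xi_k|\le2|J|/f_k$, and \eqref{jac} together with $\zeta_{k-1}\perp\bv_{k-1}$ gives $|\zeta_{k-1}|\le3|\zeta_k|+C|\xi_k|/r$. Let $U$ be the norm of $\zeta$ on the last flight, and go backwards from cut $t$, where $J=0$. Crossing a simple block and its left cut multiplies our bounds by $C_R/r$. A complex block of size $\chi$ costs a further factor of at most $r^{-3\chi}$. By \eqref{tame}, on block $t-j$ (including its left cut, and after $E$ if $j=t$),
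\begin{equation}\label{after}
|\xi_k|,\ |\zeta_k|,\ r|\phi_k|\le CUr^{1-1.01j}\, ,\qquad\text{and}\qquad G\le CUr^{-1.01t}\, .
\end{equation}
Thus $U>0$. We let $e$ be the direction of $\zeta$ on the last flight. It depends only on $x$ and $t$.

\smallskip\noindent\emph{Step 3: The Wronskian.}
We follow the quantity $\delta p\cdot\zeta-\xi\cdot\delta\bv$ along the string. At the right end it equals $rU\,e\cdot\delta\bn$. Using $\bv\cdot\delta\bv=-\frac12|\delta\bv|^2$ and $\bn\cdot\delta\bn=-\frac12|\delta\bn|^2$, we find that its increments along a flight and at a collision are, respectively,
\begin{equation}\label{incr}
\delta\tau\,\zeta\cdot\delta\bv+\tfrac12\beta|\delta\bv|^2\, ,\qquad
-\delta f\,\xi\cdot\delta\bn-\tfrac r2\phi|\delta\bn|^2-\delta f\,\xi\cdot\bn\, .
\end{equation}
The last term vanishes except at a hit $E$, where it is at most $r^{3T}$ in absolute value. At a miss $E$, the increment is $\phi\,\bn\cdot\delta p=\phi\cdot O(r^{3T}+|\delta\bn|^2)$. All other terms are quadratic in the differences.

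On block $t-j$, including its left cut, Lemma~\ref{contr} and \eqref{tame} bound $|\delta\bv|$, $|\delta f|$, $|\delta\tau|$ and $|\delta\bn|$ by $Cr^{0.98j}$. This block has at most $j+1$ vertices. By \eqref{after}, the increments after $E$ add up to at most
\[
CU\sum_{j\ge1}j\,r^{1+0.95j}\le CUr^{1.9}\, .
\]
Up to $E$ there are at most $C\Theta$ vertices. As $n\ge3t$, Lemma~\ref{contr} bounds the differences there by $C\Theta^{1/2}\theta^{t-1}$. By \eqref{before}, these increments add up to at most $CG(\Theta^2\theta^{2t-2}+r^{3T})$.

At the left end, our quantity is $\delta p\cdot\zeta$. If this end is a time $\Theta$ before $E$, then $|\delta p|\le C\Theta^{1/2}\theta^{t-1}$ and $|\zeta|\le CG/\Theta$. If it is cut $-t$, then $|\delta p|\le2\theta^{2t}$ and $|\zeta|\le CG$. Using the bound on $G$ in \eqref{after}, we obtain
\[
r|e\cdot\delta\bn|\le C(r^{1.9}+r^{0.17t-2})\, .
\]
Since $t\ge R/(2\kappa)$, the claim follows.
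\end{proof}

\section{Proof of Theorems \ref{main} and \ref{count}}\label{sec4}

Call $u\in\cL$ \emph{good} if none of its prefixes or suffixes is bad. A good word begins and ends with simple blocks. Each of its complex blocks is the centre of a prefix or of a suffix. By Lemma~\ref{glue}, any good words can therefore be joined into a word of $\cL$, with one step from $\mathcal E$ inserted at each junction. If $G_n$ is the weight of the good words in $\cL_n$, we get $(cG_n)^k\le Z_{k(n+1)}$ for all $k$. The definition of $h$ then gives
\begin{equation}\label{good}
G_n\le C_0-1\qquad\text{for all }n\, ,
\end{equation}
where $C_0$ depends only on $\Gamma$.

\subsection{Second Key Lemma}
For a complex block $B$, set
\[
q_n(B)=\sup_{u^-\in\cL_n}W\{u\in\cL_n:u^-Bu\in\cB_n\}\, ,\qquad q_n=\sum_BW(B)\,q_n(B)\, .
\]

\begin{lemma}[Induction on the Scale]\label{key2}
Suppose that $Z_k\le C_0$ for all $k\le N$. Then, for all $n\le N$,
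\[
q_n(B)\le M(B)^8(n+1)^{-4}\, ,\qquad\text{and hence}\qquad q_n\le\ve(n+1)^{-4}\, .
\]
\end{lemma}

\begin{proof}
We argue by induction on $n$. Fix $B$, with $m$ steps, and write $M=M(B)\ge R^3$. If $n\le M$, the bound $q_n(B)\le C_0$ suffices. So let $n>M$, fix $u^-$, and let $x\in\Sigma$ satisfy $x_{[-n,0]}=u^-B$ and $\chi_0(x)\ge n/10$.

\smallskip\noindent\emph{Step 1: Choosing an event.}
Some event of $x_0$ has depth at least $cn/|B|$. Truncate all depths at $n$, and start from this event. Stop if the sum of the depths of the later hits is at most $\kappa/24$ times the current depth. Otherwise move to the next hit. Each move divides the sum of the current and later depths by at most $K$. So we stop at an event $E$ with truncated depth $\lambda\ge cn/(|B|K^m)$, and no later hit is affected by the truncation. Let $T$ be the power of $2$ with $3T\le\lambda<6T$. Then $T\ge cn|B|^2/M\ge4|B|/\kappa$, and
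\[
n/M\le T\le n/3\, ,\qquad\lambda_E\ge3T\, ,\qquad\chi^E_0\le\kappa T/2\, .
\]

Fix $T$. If $\sum_{i=1}^T\chi_i\le\kappa T/2$, Lemma~\ref{key1} applies. Summing over $E$, the corresponding words $x_{[1,n]}$ have weight at most
\begin{equation}\label{alt1}
C|B|e^{-\eta T}\, .
\end{equation}

\smallskip\noindent\emph{Step 2: Many later blocks are large.}
Suppose instead that $\sum_{i=1}^T\chi_i>\kappa T/2$. For each power of two $s\in[R/2,T]$, put
\[
a_s=\max\Bigl\{\frac T{s^2},\ \frac\kappa{30}\sqrt{\frac Ts}\Bigr\}\, .
\]
For some $s$, at least $a_s$ indices $i\in[1,T]$ have $\chi_i\ge s$. Otherwise no size reaches the largest $s$, for which $a_s<1$, and
\[
\sum_{i=1}^T\chi_i\le\sum_s2sa_s\le8T/R+7\kappa T/30<\kappa T/2\, .
\]
Fix this $s$, put $a=\lceil a_s\rceil$, and let $i_1<\dots<i_a$ be such indices. Write $g_j=i_{j+1}-i_j$.

\smallskip\noindent\emph{Step 3: Counting.}
We split $x_{[1,n]}$ just before each $i_j$. We bound the weight of each piece given everything to its left.
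\begin{itemize}
\item The piece $x_{[1,i_1)}$ completes a bad word of radius $i_1-1$ centred at $0$. Its weight is at most $\min(C_0,M^8i_1^{-4})$, whose sum over $i_1$ is at most $CM^2$.
\item For $j<a$, the piece starting at $i_j$ has $g_j$ blocks. Its first $\min(g_j,s)$ blocks complete a bad word centred at $i_j$. Its weight is at most $C_0\ve\min(g_j,s)^{-4}$.
\item The last piece has at least $s$ blocks, as $2T\le n$. Its weight is at most $C_0\ve s^{-4}$.
\end{itemize}
All these bad words have radius less than $n$, so the induction hypothesis applies to them. Since $\sum g_j\le T$, we may insert the factor $e^a\prod_je^{-ag_j/T}\ge1$ before summing over the gaps. As $a\ge T/s^2$,
\[
\sum_{g\ge1}\min(g,s)^{-4}e^{-ag/T}\le2+s^{-4}T/a\le3\, .
\]
We may assume $3eC_0\ve\le1/2$. The words of Step 2 then have total weight at most
\begin{equation}\label{alt2}
CM^2\sum_s2^{-\frac\kappa{30}\sqrt{T/s}}s^{-4}\le CM^2T^{-4}\, .
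\end{equation}
Summing \eqref{alt1} and \eqref{alt2} over the powers of two $T\ge n/M$ gives $q_n(B)\le CM^6n^{-4}$. This is at most $M^8(n+1)^{-4}$, because $M\ge R^3$ and $C$ does not depend on $R$.
\end{proof}

\subsection{Uniform counting bounds}

\begin{proposition}\label{unif}
For all $n\ge0$ and all real $T$,
\begin{gather*}
Z_n\le C_0\, ,\qquad W(\cB_n)\le C_0\ve(n+1)^{-4}\, ,\\
N(T):=W\{u\in\cL:T\le L(u)\le T+1\}\le C\, .
\end{gather*}
\end{proposition}

\begin{proof}
Suppose $Z_k\le C_0$ for $k<n$. Lemma~\ref{key2} gives $W(\cB_j)\le Z_jq_j\le C_0\ve(j+1)^{-4}$ for $j<n$. A word which is not good has a bad prefix or suffix. By \eqref{good},
\[
Z_n\le G_n+2\sum_{2j+1\le n}W(\cB_j)Z_{n-2j-1}\le C_0-1+C\ve\le C_0\, .
\]
This proves the first two bounds by induction.

Let $N_g(T)$ be the contribution of good words to $N(T)$. Joining $k$ such words gives a word with at most $Ck(T+1)$ blocks. In this word, each junction is determined by the previous one up to $C$ choices. Hence $(cN_g(T))^k\le C^kk(T+1)$ for all $k$, and $N_g(T)\le C$. Removing a bad prefix or suffix from the other words gives $N(T)\le C+C\ve\sup_{T'\le T}N(T')$. This supremum is finite by the first bound, and the last bound follows.
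\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

\emph{Step 1: Reduction to $\Sigma$.}
Let $\nu$ be an ergodic measure of the flow. If almost no trajectory has a transversal collision, $\nu$ has zero entropy. Otherwise itineraries determine trajectories. If they have no cuts, they are concatenations of units. Since the sum of $e^{-h_0|\cdot|/4}$ over all units is less than $1$, Abramov's formula bounds the entropy of $\nu$ by $h_0/3<h$. In the remaining case, $\nu$ is isomorphic to the suspension under $\tau$ of an ergodic measure $\mu$ on $\Sigma$ with $\int\tau\,d\mu<\infty$. Its entropy is then $h_\mu(\sigma)/\int\tau\,d\mu$.

Let $\mu$ be any invariant probability measure on $\Sigma$ with $\int\tau\,d\mu<\infty$. Let $H_n$ be the entropy of the distribution of $x_{[0,n)}$. If $\cU\subset\cL_n$ has probability $\alpha$, Jensen's inequality gives
\begin{equation}\label{jensen}
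H_n-h\int L(x_{[0,n)})\,d\mu\le\alpha\log W(\cU)+(1-\alpha)\log C_0+\log2\, .
\end{equation}
With \eqref{almost}, this shows that $h_\mu(\sigma)\le h\int\tau\,d\mu$. Call $\mu$ \emph{maximal} if equality holds.

\smallskip\noindent\emph{Step 2: Maximal measures and the upper Gibbs bound.}
Suppose that an invariant probability measure $\mu$ satisfies, for some $C'$,
\begin{equation}\label{gibbs}
\mu([u])\le C'W(u)\qquad\text{for all }u\in\cL\, .
\end{equation}
Then $\int\tau\,d\mu<\infty$ and $H_n\ge h\int L(x_{[0,n)})\,d\mu-\log C'$. So $\mu$ is maximal, and so are almost all its ergodic components.

Such measures exist. For $u\in\cL_n$, pick $x^u\in\Sigma$ with $x^u_{[0,n)}=u$. The measures
\[
\frac1{nZ_n}\sum_{u\in\cL_n}\sum_{0\le i<n}W(u)\,\delta_{\sigma^ix^u}
\]
satisfy \eqref{gibbs} with $C'=C_0^2$, apart from the terms with $i$ near the ends. They are therefore tight, and their limit points satisfy \eqref{gibbs}.

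Conversely, let $\mu$ be ergodic and maximal. Fix a word $u$ and $\delta>0$. Let $\cU\subset\cL_n$ consist of the words in which $u$ occurs at least $(\mu([u])-\delta)n$ times. Then $\alpha\to1$ as $n\to\infty$, and the left side of \eqref{jensen} is nonnegative. So $W(\cU)\ge1/3$ for large $n$. Counting occurrences of $u$ gives
\[
(\mu([u])-\delta)\,n\,W(\cU)\le nC_0^2W(u)\, .
\]
Hence \eqref{gibbs} holds with $C'=3C_0^2$.

It follows that $\mu(\chi_0\ge n/10)\le CW(\cB_n)\le Cn^{-4}$, so $\chi_0$ is integrable. Thus almost no trajectory has a tangency, the suspension of $\mu$ maps isomorphically to a measure of the billiard flow, and this measure is adapted. We conclude that $\htop(\Phi^1)=h$, and that ergodic MMEs correspond exactly to ergodic maximal measures. By \eqref{hbounds}, $h\to h_0$ as $r\to0$.

\smallskip\noindent\emph{Step 3: A Markov shift.}
Call $u\in\cL_n$ \emph{heavy} if the sum of $|B|$ over its complex blocks exceeds $n-1$. Call a word \emph{forbidden} if it is bad or heavy. By Markov's inequality and \eqref{eps}, the heavy words in $\cL_n$ have weight at most
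\[
e^{-h_0(n-1)/2}\sum_{j\ge1}\binom njC_0^{j+1}\ve^j\le C\ve e^{-h_0n/4}\, .
\]
Therefore
\begin{equation}\label{forb}
W\{u\in\cL_n:u\text{ forbidden}\}\le C\ve n^{-4}\, .
\end{equation}
Shrinking bad words concentrically, and splitting heavy words in two, gives two properties.
\begin{itemize}
\item[(F1)] If a forbidden word has a simple block at position $i$, it has a forbidden subword which begins or ends at $i$.
\item[(F2)] A forbidden word with more than $n\ge2$ blocks has a forbidden subword with between $n/2$ and $n$ blocks.
\end{itemize}

A position of $x\in\Sigma$ is \emph{free} if it lies in no forbidden subword of $x$. It then carries a simple block. For an ergodic maximal $\mu$, \eqref{gibbs} and \eqref{forb} show that position $0$ fails to be free with probability at most $C\ve<1$. So $\mu$ is carried by the set $\tilde\Sigma$ of sequences with infinitely many free positions in both directions.

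Suppose that $0$ is free in $x$ and in $y$, and that $x_0=y_0$. Let $z$ agree with $x$ on $(-\infty,0]$ and with $y$ on $[0,\infty)$. Apply Lemma~\ref{glue} to the subwords of radius $|j|$ centred at the complex positions $j$. This gives $z\in\Sigma$, and $0$ is free in $z$ by (F1). Moreover, whether a position on one side of a free position is free depends only on that side.

Call $x_{[i,j]}$ an \emph{excursion} if $i<j$ are consecutive free positions. By the above, and since $\Sigma$ is closed, $\tilde\Sigma$ consists exactly of the bi-infinite concatenations of excursions overlapping in their end blocks. So $\tilde\Sigma$ is a countable Markov shift, whose states are excursions $x_{[i,j]}$ with a marked position in $[i,j)$. It is transitive, because any two distinct short steps form an excursion.

If $i\le0<j$ are consecutive free positions of $x$, put
\[
\tilde\tau(x)=\tau(x)-L(x_0)+\frac1{j-i}\sum_{i\le i'<j}L(x_{i'})\, .
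\]
Excursions are not heavy, so $1/2\le\tilde\tau\le R+2$. By Lemma~\ref{contr}(b), $\tilde\tau$ is H\"older on the Markov shift. It has the same sum as $\tau$ over each excursion, so the two suspensions over $\tilde\Sigma$ are isomorphic. By Step 1, their entropy is at most $h$. Every ergodic maximal measure thus gives an MME of the suspension under $\tilde\tau$. By Theorem~\ref{LLS}(a), there is exactly one maximal measure $\mu_*$, and hence exactly one MME $\nu_*$.

\smallskip\noindent\emph{Step 4: The Bernoulli property.}
Take $w\in\cP$ with $|w|=1$, and a short step $w'$ not parallel to $w$. Let $u_n$ consist of $w'$ followed by $n$ steps $w,-w,w,\dots$, and put $L_n=L(u_n)$. The minimising polygon meets its end balls orthogonally. Travelled forth and back, it is a periodic trajectory of length $2L_n$ with only simple blocks. The periodic trajectory with steps $w,-w$ has length $2(1-2r)$. All these belong to $\tilde\Sigma$.

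Deleting the last flight shows that $L_{n+1}\ge L_n+1-2r$. Equality would put the last flight on the axis of the two balls. The reflection law would then put all flights on this axis, contrary to the choice of $w'$. On the other hand, by Lemma~\ref{contr}(b), the last vertex approaches the axis as $n\to\infty$. So $L_{n+1}-L_n-(1-2r)$ is positive and tends to $0$. The periods thus lie in no discrete subgroup, and Theorem~\ref{LLS}(b) applies. \qed

\subsection{Proof of Theorem \ref{count}}
Fix a Lipschitz function $\psi\ge0$ with compact support. In this proof, constants may depend on $\psi$. Consider the invariant measures
\[
m_t=\sum_{n\ge1}\ \sum_{x\in\Sigma,\ \sigma^nx=x}e^{-h\tau_n(x)}\psi(t-\tau_n(x))\,\delta_x\, .
\]

\smallskip\noindent\emph{Step 1: Limit points.}
For fixed $n$, the terms of period $n$ have total mass tending to $0$ as $t\to\infty$, because $Z_n<\infty$. For $u\in\cL_k$, the bound on $N(T)$ shows that the terms with $n\ge k$ give mass at most $CW(u)$ to $[u]$. So the family $m_t$ is tight, and $\tau$ is uniformly integrable for it. Its limit points satisfy \eqref{gibbs}. By Step 2 of \S\ref{pfmain} and uniqueness, they are multiples of $\mu_*$. Let $m_t\to b\mu_*$ along some sequence. We show that $b=\int\psi/\int\tau\,d\mu_*$.

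\smallskip\noindent\emph{Step 2: Long forbidden words are negligible.}
Call a term $(x,n)$ \emph{exceptional} if $x$ contains a forbidden word with more than $n$ blocks. By (F2) and \eqref{forb}, the exceptional terms of period $n\ge2$ have mass at most $Cn\cdot n^{-3}$, uniformly in $t$. So their total mass tends to $0$ as $t\to\infty$. Among the other terms, those for which a given position lies in a forbidden word with more than $k$ blocks have mass at most $C\sum_{j>k}j^{-3}$.

A cylinder $D$ of the Markov shift $\tilde\Sigma$ is defined by prescribing a word and asking that its two end positions be free. If we only ask that they lie in no forbidden word with at most $k$ blocks, we obtain a closed and open subset of $\Sigma$. Letting $k\to\infty$, the bounds above give $m_t(D)\to b\mu_*(D)$ along our sequence.

\smallskip\noindent\emph{Step 3: Mixing.}
Let $D$ be a cylinder of $\tilde\Sigma$ on the coordinates $[-k,k]$. Below, $o(1)$ tends to $0$ as $k\to\infty$, uniformly in $n$ and $D$. For $n>2k$, the set $D\cap\sigma^{-n}D$ is a disjoint union of cylinders on $[-k,n+k]$, one for each $x\in D$ with $\sigma^nx=x$. On the cylinder of $x$, the Birkhoff sum $\tilde\tau_n$ equals $\tau_n(x)+o(1)$. By Theorem~\ref{LLS}(a), this cylinder has measure $e^{-h\tau_n(x)+o(1)}\mu_*(D)$.

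The suspension flow is mixing. Applying this to thin flow boxes over $D$ gives, for every continuous $\psi_1$ with compact support,
\[
\lim_{t\to\infty}\sum_n\int_{D\cap\sigma^{-n}D}\psi_1(t-\tilde\tau_n)\,d\mu_*=\mu_*(D)^2\,\frac{\int\psi_1}{\int\tau\,d\mu_*}\, .
\]
Take for $\psi_1$ the supremum and the infimum of the small translates of $\psi$. We get $b=\int\psi/\int\tau\,d\mu_*+o(1)$. Letting $k\to\infty$ identifies $b$. Hence $m_t\to b\mu_*$ as $t\to\infty$.

\smallskip\noindent\emph{Step 4: Closed orbits.}
Closed orbits having a cut and no tangency correspond bijectively to periodic orbits of $\Sigma$ whose sizes are all finite. The rest is negligible:
\begin{itemize}
\item Every code of a closed orbit with a cut and a tangency is exceptional.
\item The terms in which $n$ is not the least period have mass $O(te^{-ht/2})$, by the bound on $N(T)$.
\item Closed orbits without cuts are cyclic sequences of units, so $O(e^{h_0t/3})$ of them have length at most $t$.
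\end{itemize}
Passing to the suspension, and using the uniform integrability of $\tau$, we obtain
\[
\sum_\gamma\ell(\gamma)e^{-h\ell(\gamma)}\psi(t-\ell(\gamma))\,\nu_\gamma\longrightarrow\Bigl(\int\psi\Bigr)\nu_*\, .
\]
Approximate $e^{-hs}\mathbf 1_{[0,S]}(s)$ from above and below by such functions $\psi$. This gives, for every $S>0$,
\[
te^{-ht}\sum_{t-S\le\ell(\gamma)\le t}\nu_\gamma\longrightarrow\frac{1-e^{-hS}}h\,\nu_*\, .
\]
Summing the case $S=1$ over unit intervals shows that, for large $t$, at most $Ce^{-hS}e^{ht}/t$ closed orbits are shorter than $t-S$. Letting $S\to\infty$ proves both assertions. \qed

\end{document}
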